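# Capacitated Partial Clustering

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $k$-median clustering when every cluster has capacity $u$ and a prescribed number of points may be discarded. We give a deterministic polynomial-time constant-factor approximation in every metric space. It respects the capacity, the number of centers and the number of outliers exactly. To our knowledge, earlier algorithms that respect all three constraints either lose a logarithmic factor or take time exponential in $k$. The algorithm divides the input into sites, summarizes each site by the cost of its possible shares of the budget, and allocates the budgets on a compressed graph.

## 1 Introduction

Two requirements recur in applications of clustering: no cluster may be too large, and some points are too noisy to be clustered. Each makes the natural linear program for $k$-median useless, and they interact. Discarding a few points can save a whole center, while opening a center creates room that distant points may use. Constant factors are known for the combination under the $k$-center and facility location objectives. In this paper we obtain one for $k$-median.

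**Models and Problems.** As in [GLZ17], centers are chosen among the input points.

**Definition 1.1 (capacitated $(k,z_0)$-median).** We are given $N$ points in a metric space and integers $1\le k,u\le N$ and $0\le z_0\le N$ with $ku+z_0\ge N$. Choose at most $k$ input points as centers, discard at most $z_0$ points, and assign the others to centers, at most $u$ to each. The cost is the sum of the assignment distances.

**Our Results.** We give a deterministic polynomial-time $O(1)$-approximation for this problem (Theorem 6.3).

| Objective, with capacities and outliers | Ratio | Time | Source |
|---|---|---|---|
| center | $O(1)$ | polynomial | [CK14] |
| facility location | $60/11+\epsilon$ | polynomial | [Dab26] |
| median | $O(\log N)$ | polynomial | tree embedding (folklore) |
| median | $3+\epsilon$ | FPT in $k,z_0,1/\epsilon$ | [DGI23] |
| median | $O(1)$ | polynomial | this paper |

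The ratio and the exponent of the running time are very large absolute constants. We do not treat non-uniform capacities or a separate set of candidate centers.

**Technical Overview.** Our approach resembles the method of Guha, Li and Zhang [GLZ17] for distributed clustering with outliers. Their sites report cost as a function of a share of the budget, and a coordinator allocates the budget by sorted marginal costs. Two solutions on either side of a target are combined at the cost of their convex combination. We use analogous steps inside a sequential algorithm, together with a variant of their compressed graph, in which a collapsed object hangs from a tentacle. Three obstacles arise.

First, the sites are not given. We construct them from a guess of the optimal flow, which the ellipsoid method corrects. In units of one capacity, the demand of an ordinary site is then nearly an integer at every scale (Sections 3 and 5).

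Second, leftover points compete for leftover capacity, so the cost is not separable. We show that each point may be charged its own marginal cost in the convex cost profile of partial matching. This loses a factor of 3, whichever centers are opened (Section 4).

Third, working at distance scale $t$ costs $O(\mathrm{OPT}/t)$ extra centers. We increase $t$ until the budgets are met. If the resulting solution is too expensive, we combine it with those of the previous scale (Section 6).

**Related Work.** Clustering with outliers was introduced by Charikar et al. [CKMN01]. Without capacities, Chen [Che08] gave the first constant factor for $k$-median, and [KLS18, GMZ21] improved it. Lemma 4.2 adapts the preprocessing and iterative rounding of [KLS18].

With capacities and no outliers, constant factors are known if the number of centers [Li15] or the capacities [DL16, DL26] may be exceeded by a factor $1+\epsilon$. The best published ratio without violation is $O(\log k)$ [ABM+19].

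Our use of the ellipsoid method follows [ASS14, Li15]. Algorithm 1 borrows from moat growing [GW95] and from the truncated distances of [GM09].

## 2 Preliminaries

**Notation.** For a vector $a$, write $a(A)=\sum_{v\in A}a_v$, and let $a^\pm$ be its positive and negative parts. An *edge* is a pair of points, and $\partial A$ is the set of edges leaving $A$. *Lipschitz* means 1-Lipschitz. For $\omega\ge0$ put
$$T_\omega(a)=\max\{\langle\phi,a\rangle:\phi\text{ Lipschitz},\ 0\le\phi\le\omega\},\qquad T=T_\infty .$$
By duality, this is the least cost of shipping $a^+$ into $a^-$ when a unit at $v$ may pay $\omega(v)$ instead.

**Solutions.** Let $V$ be the set of distinct locations, with metric $d_0$ scaled to be integral. Let $\mu_v$ be the number of points at $v$ divided by $u$. Put $z=z_0/u$ and $\sigma=k+z-\mu(V)\ge0$. Below, $\mu$ and $k$ may also be negative.

A *solution* $\Sigma$ consists of centers $n\in\mathbb Z^V$, *waste* $w\ge0$, *outliers* $o\ge0$, and a flow with net outflow $\mu-o+w-n$. Its cost is that of the flow, and its *count* is $n(V)$. Let $x^\Sigma_e$ be the absolute flow on $e$, and let $\nu^\Sigma=w+o$. A *$(k',z')$-solution* has $n(V)\le k'$ and $o(V)\le z'$. A $(k,z)$-solution is *feasible*.

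Three operations are free.

- *Padding* adds a center with a unit of waste, or equal waste and outliers at one point. So we may assume equality in both bounds.
- A *trade* removes a center and adds a unit of outliers at the same point.
- *Mirroring* negates $\mu$, $n$ and the flow, and exchanges $w$ with $o$. It turns padded feasible solutions of $(\mu,k,z)$ into those of $(-\mu,-k,\sigma)$.

**Lemma 2.1.** For the input $\mu\ge0$, a feasible solution of cost $c$ yields a clustering of cost at most $4uc$.

*Proof.* The solution gives a transport of cost at most $c$ from $\mu+n^-$ into $n^+$ that leaves at most $z$ unshipped. Regard $n^\pm$ as unit copies. Following [Li15], reship the amounts sent by the negative copies into the positive copies by an extreme minimum-cost plan. It costs at most $c$. Its support is a forest with at most one partly filled copy per tree, so it uses $n^-(V)-j$ copies for some $j\ge0$.

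Start the shipments of the negative copies at the used copies instead, and cancel these new sources against the used copies. This gives a $(k+j,z-j)$-solution with $n\ge0$ and cost at most $2c$. Close at most $j$ centers and discard their loads. Flow integrality gives an integral assignment. Replacing each center by the nearest point of its cluster at most doubles the cost. ∎

To *glue* two points is to give them distance zero and take shortest paths. The *price* is their previous distance.

**Lemma 2.2.** Undoing a gluing increases the cost of a solution by at most half the price, and preserves count, waste and outliers.

*Proof.* Let $y$ be the net flow across the glued pair. Move the nearest integer to $y$ many centers in the opposite direction, and ship the remainder. ∎

**Marginal Costs.** Consider unit *clients* and unit *slots* in a metric space. The Hungarian method, run on the transshipment formulation, gives at each time $\tau\ge0$ a matching and a set $R_\tau$ of points with the following standard properties.

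- The potential $\chi_\tau=\int_0^\tau\mathbf 1_{R_{\tau'}}\,d\tau'$ is Lipschitz. It drops from each matched client to its slot by exactly their distance.
- $R_\tau$ contains every unmatched client, no free slot, and both or neither end of each matched pair.
- Matched clients and slots stay matched. Hence $\chi_\tau=\tau$ at unmatched clients and $\chi_\tau=0$ at free slots.

Let $c_v\le\infty$ be the time at which client $v$ is matched. It is the marginal cost of adding $v$ to the earlier clients. The minimum cost of matching a set of clients is supermodular [Sha62], so
$$\text{any set }J\text{ of clients can be matched at cost at most }\textstyle\sum_{v\in J}c_v.\tag{1}$$

**Round or Cut.** Given a point of a polytope containing the vector of an optimum, our procedures either succeed or return an inequality that the optimum satisfies and the point violates. The inequalities have polynomial encoding length, independent of the point. The ellipsoid method therefore reaches a success in polynomial time [GLS88].

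## 3 Clustering with Full Clusters

We first treat $\sigma=z=0$. The tools developed here are used again in Section 5.

### 3.1 Calm balls

A *layout* is a partition of $V$ with a metric $D$ on the parts. Let $m_A$ be an integer nearest to $\mu(A)$, and let $\xi_A=\mu(A)-m_A$. Balls $(A,r)$ are open, and their radii are powers of two. The *cone* of $(A,r)$ is $(r-D(A,\cdot))^+$. The ball is *calm* if $|\langle\phi,\xi\rangle|\le r/112$ for every Lipschitz $\phi$ between $0$ and its cone.

The *load* of the ball under $(x,\nu)$ is
$$\nu(\text{ball})+\sum_e x_e\min\{1,D_e/r\}.$$
The sum is over edges joining distinct parts, at least one of them in the ball, and $D_e$ is the distance between these parts. The *$x$-load* omits $\nu$.

**Lemma 3.1.** If $\psi\ge0$ is $L$-Lipschitz with $L\ge1$, and lies below the maximum of the cones of calm balls $(A_i,r_i)$, then $|\langle\psi,\xi\rangle|\le\frac L{56}\sum_i r_i$.

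*Proof.* Let $\psi_i$ be the minimum of $\psi$ and the maximum of the first $i$ cones. Then $\psi_i-\psi_{i-1}$ is $2L$-Lipschitz and lies between $0$ and the $i$th cone. ∎

**Lemma 3.2.** Suppose all balls $(A,r)$ with $r\le14\omega(A)$ are calm. For every integer vector $q$, some maximizer $\phi$ of $T_\omega(q)$ has $|\langle\phi,\xi\rangle|\le T_\omega(q)/2$. Consequently
$$\max_\pm T_\omega(\pm\xi)\le3\max_\pm T_\omega(\pm(\xi-q)).\tag{2}$$

*Proof.* Take a maximizer with least sum. For a part $v$ and $0\le\tau<\phi(v)$, lowering $\phi$ slightly on $\{\phi>\tau+D(v,\cdot)\}$ preserves feasibility. So $q$ has positive sum on this set, and hence sum at least 1. Integrating over $\tau$ gives
$$\langle(\phi-D(v,\cdot))^+,q\rangle\ge\phi(v).\tag{3}$$

Let $S_v=\{\phi>D(v,\cdot)\}$. Call $v$ a *peak* if $\phi(v)>0$ and $\phi\le2\phi(v)$ on $S_v$. From a non-peak with $\phi(v)>0$ we can move to some $v'$ with $\phi(v')>\max\{2\phi(v),D(v,v')\}$. Repeating this, we reach a peak $v^*$ after distance at most $2\phi(v^*)$.

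Choose peaks $v_i$ with disjoint sets $S_{v_i}$ greedily, by decreasing $\phi$. Every peak is within $4\phi(v_i)$ of a chosen peak $v_i$ that is at least as high. Thus $\phi\le\max_i(7\phi(v_i)-D(v_i,\cdot))^+$.

The functions in (3) for the $v_i$ sum to $\phi-\min\{\phi,\min_iD(v_i,\cdot)\}$, half of which is feasible. Therefore $\sum_i\phi(v_i)\le2T_\omega(q)$. Round the radii $7\phi(v_i)$ up and apply Lemma 3.1.

It follows that $T_\omega(\pm q)\le2T_\omega(\pm(q-\xi))$, which gives (2). ∎

**Lemma 3.3.** Let $\beta$ be Lipschitz. Either all balls with $r\le\beta(A)$ are calm, or we can find one of them whose load is at least $\gamma=10^{-4}$ under $(x^\Sigma,\nu^\Sigma)$ for every solution $\Sigma$.

*Proof.* Calmness is tested by linear programming. Put $q_A=n(A)-m_A$. For radii below the least distance, calmness means $|\xi_A|\le1/112$, and the load is at least $|\xi_A-q_A|\ge|\xi_A|$. If such a ball fails, we are done.

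Otherwise take a failing ball $(A,r)$ of least radius, and let $\omega$ be its cone divided by 28. Lemma 3.2 applies. The flow of $\Sigma$ gives $T_\omega(\pm(\xi-q))\le r\cdot\text{load}$. By (2), $r/(112\cdot28)\le3r\cdot\text{load}$. ∎

### 3.2 The decomposition

Let $x\ge0$ satisfy $\sum_ex_ed_0(e)\le B$. Fix $\eta>0$, put $\epsilon=\eta/64$, and define *scales* $t_j=64^jt_0$, where $t_0\le1/4$ is a power of two.

Algorithm 1 maintains a glued metric $d$, a partition into *blocks*, and a set of *hubs*. Block $A$ lies within radius $\rho_A$ of its center $p_A$. Distances and loads of blocks are measured between centers. A *chain* from hub $h$ is a sequence of blocks $A_0,\dots,A_m$ with $d(h,A_0)=0$. Its length is
$$\sum_i\big(d(A_{i-1},A_i)-2\rho_{A_{i-1}}-2\rho_{A_i}\big)^+ .$$
Let $\delta_h(A)\le d(h,A)$ be the least length of a chain from $h$ to $A$.

> **Algorithm 1.** Start with singleton blocks of radius 0 and no hubs. In phase $j=0,1,\dots$, with $t=t_j$:
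> 1. While some block $A$ is farther than $3t$ from all hubs and $(A,t)$ has $x$-load above $\eta$, make $p_A$ a hub (a *seed*).
> 2. Apply these rules exhaustively, preferring (a).
>    - (a) Glue two hubs within distance $30t$, and keep one of them.
>    - (b) If some chain from $h$ of length at most $4t$ ends farther than $12t$ from $h$, take such a chain with fewest blocks and glue its centers to $h$ in order.
> 3. Simultaneously for all hubs $h$: if $\bigcup\{A:\delta_h(A)\le\theta\}$ has $x$-cut at most $\epsilon$ for some $\theta\in[3t,4t]$, make it a new block with center $h$ and radius $13t$, and remove the hub.

Before Step 3, all radii are at most $t$. The children of a new block are within $12t$ of its center, so children of different new blocks are more than $6t$ apart. From phase $i$ on, a block within $3t_i$ of a hub remains so until it is absorbed. We call this *persistence*.

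**Lemma 3.4.** The gluing prices and the radii of all blocks ever formed sum to $O_\eta(B)$. No hub exists at scales beyond $O_\eta(B)$.

*Proof.* Let $W=\sum_jt_j\cdot(\text{number of hubs after Step 1 of phase }j)$. The radii sum to at most $13W$, and rule (a) pays at most $30W$.

In rule (b), minimality puts $A_1,\dots,A_m$ at distance in $(0,20t]$ from $h$, so none is already glued to a hub. The price is at most $P=\sum_id(A_{i-1},A_i)$, and $12t<P\le6t+4\sum_{i\ge1}\rho_{A_i}$. Hence $P\le8\sum_{i\ge1}\rho_{A_i}$, and each block is charged once. It remains to bound $W$.

If a hub survives Step 3, integrating over $\theta$ gives $\epsilon t\le\sum x_e\min\{d_0(e),t\}$, summed over the edges cut for some $\theta$. An edge is charged at most twice per phase. If it is charged when $d_0(e)\le t$, both its blocks are within $15t$ of the hub, and by persistence it is never cut again. Its other charges form a geometric series. So the scales of the survivors sum to at most $5B/\epsilon$.

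A seed gives $\eta t\le\sum x_e\min\{D_e,t\}$ over the edges at its ball, and the balls of one phase are disjoint. Charges with $d_0(e)>t$ are again geometric. If $d_0(e)\le t$ and $e$ joins $A$ to $A'$, the charge is at most $x_e(d_0(e)+\rho_A+\rho_{A'})$. Both blocks then have $\delta_h\le2t$ and are within $4t$ of the hub, so no later phase charges $e$ to a seed.

Blocks of positive radius have cut at most $\epsilon$. The scales of the seeds therefore sum to at most $(5B+26\epsilon W)/\eta$. Altogether $W\le5B/\eta+26W/64+320B/\epsilon$. ∎

**Lemma 3.5.** At any time after Step 1 of phase $i$, let block $A$ be farther than $3t_i$ from all hubs. Then $(A,t_i)$ has $x$-load at most $\eta+\epsilon$, and $(A,r)$ has $x$-load at most $65\eta$ for all $r\le t_i$.

*Proof.* By persistence, $A$ has been this far from all hubs since phase $i$ began or since its creation, whichever is later. No gluing in that period has changed its distances of value at most $3t_i$. If $A$ was created in phase $i$ or later, its ball is $\{A\}$ and has load at most $\epsilon$.

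Otherwise the load was at most $\eta$ just after Step 1 of phase $i$, and the ball has gained no block since. An edge can contribute more now only if it then had $D_e<t_i$ and the block at its other end has since been absorbed. Call such a block *lost*. Lost blocks were within $2t_i$ of $A$.

Consider the first phase $l\ge i$ that absorbs a lost block, say into $A'$. No other new block of that phase contains one, because $4t_i<6t_l$. Afterwards, $A$ and all remaining lost blocks are within $16t_l\le2\rho_{A'}$ of $A'$. They therefore have equal $\delta_h$ for every $h$, and are absorbed together or not at all. Since $A$ is still a block, all the edges in question lie in $\partial A'$. They add at most $\epsilon$.

For the last claim, round $r$ up to a scale, which loses a factor of at most 64. Below $t_0$ the load is constant, since distances are integers. ∎

**Theorem 3.6.** Let $\sigma=z=0$ and $B>0$. In polynomial time we can find a feasible solution of cost $O(B)$, or conclude that none costs at most $B$.

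*Proof.* Apply round or cut to $\{x\ge0:\sum x_ed_0(e)\le B\}$. Run Algorithm 1 with $\eta=\gamma/100$ until no hub remains and $t$ exceeds the diameter. Add a root block $V$, centered at the center of any remaining block.

For each formed block $A$, including the root, define a layout in the metric at its creation. Its parts are the children at positive distance from $p_A$, and one part located at $p_A$ containing the rest of $V$. Put $\beta=D(p_A,\cdot)/200$. By Lemma 3.5 and $x(\partial A)\le\epsilon$, every ball with $r\le\beta$ has $x$-load at most $66\eta<\gamma$. If one is not calm, Lemma 3.3 gives a cut.

Otherwise let $a_A=\sum_{A'\text{ child}}\xi_{A'}(\mathbf 1_{p_{A'}}-\mathbf 1_{p_A})$. Split a Lipschitz function vanishing at $p_A$ into its positive and negative parts, and apply (2) with $\omega=\beta/14$. Every feasible solution then satisfies
$$T(a_A)\le16800\sum_ex^\Sigma_eD_e .$$
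If $x$ violates this inequality, we again have a cut.

Suppose there is no cut. Each edge joins two different children of only one block. Edges leaving $A$ have $D_e\le\rho_A$ and total weight at most $\epsilon$. Thus $\sum_AT(a_A)=O(B)$ by Lemma 3.4. The vector $n=\mu-\sum_Aa_A$ is integral, because the residuals $\xi$ telescope modulo 1 and $\mu(V)=k$. Finally, undo the gluings. ∎

**Corollary 3.7.** If $\sigma+z\le2$ and a feasible solution of cost at most $B$ exists, we can find one of cost $O(B)$.

*Proof.* Let $n^*$ be its padded center vector. Add demand $\sigma-z$ at one point and truncate distances at $B$. With no waste or outliers, $n^*$ now costs at most $3B$. Theorem 3.6 gives $n$ within truncated transport distance $O(B)$ of $n^*$.

In an integral transport between them, only $O(1)$ centers travel distance $B$. Guess and perform these moves. The result is within untruncated distance $O(B)$ of $n^*$, and its best flow is found by linear programming. ∎

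## 4 Partial Median with Spare Capacity

The coordinator will serve clients either by slots or by uncapacitated centers. The next lemma, together with (1), replaces the slots by individual prices.

**Lemma 4.1.** For every Lipschitz $\omega\ge0$ there is a 3-Lipschitz $\phi$ with $0\le\phi\le\omega$ and
$$\sum_{\text{clients }v}\min\{c_v,\omega(v)\}\le\sum_{\text{clients}}\phi-\sum_{\text{slots}}\phi .$$

*Proof.* Let $A_\tau=R_\tau\cap\{\chi_\tau+\omega>2\tau\}$ and $\phi=\int_0^\infty\mathbf 1_{A_\tau}d\tau$. Every slot in $A_\tau$ is matched. Its client also lies in $A_\tau$, since $\chi_\tau+\omega$ is at least as large there. Moreover, $A_\tau$ contains every unmatched client with $\omega>\tau$. Integrating proves the inequality.

The function $2\tau-\chi_\tau(v)$ grows at rate at least 1. Let $\tau(v)\le\omega(v)$ be the time at which it equals $\omega(v)$. Then $\tau(\cdot)$ is 2-Lipschitz, so $\phi(v)=\chi_{\tau(v)}(v)$ is 3-Lipschitz and at most $\omega(v)$. ∎

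A *capped instance* consists of a metric $D$, opening costs, weighted *mandatory* clients with finite caps $c_j$, and *optional* clients of equal weight with caps $c_j\le\infty$. We open a set $S$ and serve all mandatory and some optional clients. The *value* is the opening cost plus the weighted sum of $\min\{c_j,D(j,S)\}$ over served clients.

**Lemma 4.2.**

(a) If value $W>0$ is attainable with $k'$ centers and $m$ served optional clients, we can attain value $O(W)$ with the same bounds.

(b) For any convex combination of two choices, some choice opens at most the average number of centers plus 2, serves at least the average number of clients rounded down, and has $O(1)$ times the average value.

*Proof.* We prove (a) first. Scale the optional weight to 1 and sort the optional clients by cap. By exchange, we may assume that some prefix is fully served and that no later client pays its cap. Guess the prefix, make it mandatory, and drop the remaining caps.

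*Preprocessing.* For each power of two $r\le2W$, choose a maximal set $N_r$ of optional clients with at most $\lceil12W/r\rceil$ members in every ball of radius $r/8$. Let an optional client $j$ use a center at positive distance only if that distance is at most $2r$ for some $r$ with $j\in N_r$.

This raises the optimum to at most $2.5W$. Indeed, suppose a served $j\notin N_r$ has distance in $(r/2,r]$. Then $\lceil12W/r\rceil$ members of $N_r$ are within $r/4$ of $j$, and their distances lie in $(r/4,5r/4]$. At most $10W/r$ of them are served, so an unserved one can replace $j$. Each original client is replaced at most once.

For each point $i$, let $R_i$ be the least power of two $r$, if there is one, with
$$\sum_{j\text{ mandatory}}\mathrm{weight}_j\min\{c_j,(r-D(i,j))^+\}>W .$$
The optimum has a center within $R_i$ of $i$. Add a weightless client at $i$ that must be fully assigned within $R_i$.

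Solve the natural linear program, with openings $y_i$ and assignments $x_{ij}\le y_i$, under these restrictions. Also forbid opening costs above $W$ and single connections costing more than $3W$, and bound the connection cost of $i$ by $3Wy_i$.

Split each $i$ into *columns* as follows. Lay out intervals of lengths $x_{ij}/y_i$ by decreasing connection cost. Each $\theta\in[0,1)$ selects the clients whose intervals meet $\theta+\mathbb Z$, and each distinct selection becomes a column with its share of $y_i$. The connections of a column cost at most $6W$. Client $j$ is selected by a set $F_j$ of columns with $y(F_j)\le1$. Add empty columns so that $y$ sums to $k'$.

*Iterative rounding.* Round distances up to powers of two. Per unit weight, client $j$ pays
$$\sum_{i\in F_j}D(i,j)y_i+r_j(1-y(F_j)).$$
Initially $r_j=c_j$ for mandatory clients and $r_j=0$ for the others. An optional client counts as $y(F_j)$ served, or as 1 once it is *settled*. We keep the constraints $y(F_j)\le1$, together with $y(F)=1$ for a family of disjoint sets $F$, each with a radius.

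Whenever $y(F_j)=1$, settle $j$ and reset $r_j$ to its largest distance in $F_j$. Unless $F_j$ meets a member of radius at most $r_j$, insert it with radius $r_j$ and delete the members it meets. Then remove from $F_j$ the columns at distance $r_j$. The current point keeps its feasibility and its value. Reoptimize to a vertex, and repeat until $y(F_j)<1$ for all $j$.

Radii at least halve along deletions. So if a column of each member is opened, every settled $j$ has a center within $5r_j$.

The final point is a vertex of a partition matroid base polytope cut by one halfspace. It is integral or has exactly two fractional columns, which sum to 1. No $F_j$ contains a column of value 1, or both fractional columns. Open the integral columns and the fractional column that selects more unsettled optional clients. This serves at least $m$ optional clients. Only the clients of the closed column remain to be paid for.

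Let that column be at $i$, and put $\Delta=D(i,S)$. Its clients at distance at least $\Delta/1000$ from $i$ pay $O(W)$ in total. The nearer mandatory clients also pay $O(W)$: we have $\Delta\le5R_i$ whenever $R_i$ exists, so the sum defining $R_i$ is at most $W$ for $r\in[\Delta/20,\Delta/10)$. Each nearer settled optional client lies in some $N_r$ with $r\ge\Delta/11$. There are $O(W/\Delta)$ of these, and each pays $O(\Delta)$. If $S$ is empty, no client is settled and all caps together cost at most $W$.

For (b), the combination is a fractional solution. Shift its cap payments to the smallest caps, splitting one client in two at the threshold. Run the iterative rounding without the preprocessing, using the average number of centers rounded up. Open both fractional columns and keep the fractional service. For a fixed $S$, serving the cheapest clients is optimal, so the service can be made integral after rounding its total down. ∎

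## 5 Preclustering into Sites

We return to general $\sigma$ and $z$. Fix a scale $t$ and a vector $x$ with $\sum x_ed_0(e)\le B$. The parameter $\eta\le\gamma/140$ is a small absolute constant, fixed last. From now on, constants are independent of $\eta$, except that $\hat B\ge B$ denotes a sufficiently large $O_\eta(B)$.

For $A\subseteq V$ with radius $\rho_A$, let
$$\Lambda_A(x)=\sum_{e\subseteq A}x_ed_0(e)+\rho_A\,x(\partial A).$$
This bounds the cost of the flow inside $A$ when all crossing flow is redirected to its center.

> **Algorithm 2.** Run Algorithm 1 through the phase of scale $t$.
> 1. Around each remaining hub, *carve* out the blocks within distance $\theta\in[3t,4t]$, choosing $\theta$ to minimize the cut.
> 2. While one of the following holds for an uncarved block $A$, carve out the uncarved blocks within distance $\theta\in[t/2,t)$ of $A$, choosing the ball of least cut. Prefer (a).
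>    - (a) The uncarved blocks within $t/2$ of $A$ have $x$-weight above $5\eta$ to the carved region.
>    - (b) Lemma 3.3, with $\beta=t/2$ on the uncarved blocks, returns a ball centered at $A$. The carved region is treated as one distant part.
>    - (c) $\rho_A>0$, and Theorem 3.6 fails on $\mu|_A-\xi_A\mathbf 1_{p_A}$ with budget $B_A$, the least power of two at least $\Lambda_A(x)+\rho_A$.
> 3. Let $Y$ be the set of centers used in (b) and (c). Call $y\in Y$ *crowded* if at least $400/\gamma$ points of $Y$ are within $2t$ of it. Choose a maximal set of crowded points pairwise more than $4t$ apart. Merge the piece of each point of $Y$ within $4t$ of a chosen point into that of the nearest chosen point, forming *heavy groups*. Every other piece is a group by itself.

The *sites* are the groups, to which we give radius $18t$, and the uncarved blocks, which we call *ordinary*. In the *compressed graph*, the distance $D$ between two sites is that of their centers, plus a tentacle of length $18t$ for each one that is a group. All balls of radius at most $t/2$ around ordinary sites are calm and contain no group.

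Let $Y_H$ be the set of points of $Y$ in heavy groups, and put
$$\Lambda(x)=\sum_ex_ed_0(e)+\sum_{A\text{ site}}\rho_Ax(\partial A),\qquad H(\nu)=\sum_{Q\text{ heavy}}\big(\nu(Q)/2-50\big).$$

**Lemma 5.1.** We have $\Lambda(x)\le\hat B+720\eta t|Y_H|$. Algorithm 2 also yields linear inequalities that hold for every solution. If $(x',\nu)$ satisfies them and $x'\le x$, then $H(\nu)\ge\gamma|Y_H|/8$.

*Proof.* Lemma 3.4 gives $\sum x_eD_e=O_\eta(B)$ over the blocks. By averaging over $\theta$, the cuts of Step 1 total $O_\eta(B/t)$.

A cut in Step 2 is at most twice the $x$-load of $(A,t)$, and hence at most $4\eta$. A block is within $t$ of fewer than $400/\gamma$ uncrowded points, so their cuts total $O_\eta(B/t)$. Every crowded point lies in $Y_H$.

Each use of (a) lowers the boundary weight of the carved region by more than $\eta$. So the sum of all cuts is at most five times the sum of the cuts from Step 1, (b) and (c). Each cut edge is counted by at most two groups, which proves the first claim.

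In (b), the inequality says that the load is at least $\gamma$. The $x$-load is at most $70\eta\le\gamma/2$, so the ball has $\nu\ge\gamma/2$.

In (c), the inequality is $\Lambda_A(x^\Sigma)+\rho_A\nu^\Sigma(A)\ge B_A$. It holds because we may move the waste and outliers to $p_A$ and adjust the count there. It forces $\nu(A)\ge1$.

Thus each piece of $Y$ has $\nu\ge\gamma/2$, and a heavy group contains at least $400/\gamma$ pieces. ∎

Define the *base count* $b_A=\lfloor\mu(A)+1/4\rfloor\le m_A$, and redefine $\xi_A=\mu(A)-b_A\in[-1/4,3/4)$. Nothing changes at ordinary sites. Put $M=\sum_Am_A$.

The sites now compute their local solutions. An ordinary site has one from test (c), with count $b_A$ and its residual $\xi_A$ at the center. These cost at most $\hat B$ in total.

A group $Q$ applies Corollary 3.7 with counts $m=b_Q$ and $m=b_Q+1$, allowing $(\mu(Q)-m)^+$ outliers. It tries budgets in powers of two from $B/|V|$ upwards, and reports the two costs $g_Q^0$ and $g_Q^1$. For a set $S$ of sites, the *site cost* is $\sum_{Q\in S}g_Q^1+\sum_{Q\notin S}g_Q^0$.

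For a solution $\Sigma$, write $\Lambda=\Lambda(x^\Sigma)$ and $q_A=n(A)-b_A$, and put
$$s^+=\sum_{Q\text{ group}}(q_Q-1)^+,\qquad s^0=\sum_{Q\text{ group}}\min\{w(Q),o(Q)\}.$$
Since $|w(Q)-o(Q)|\le|q_Q-\xi_Q|+x^\Sigma(\partial Q)$, we have
$$s^++s^0+\sum_{Q\text{ group}}q_Q^-\ \ge\ \sum_{Q\text{ heavy}}\big(\nu^\Sigma(Q)/2-1\big)-\Lambda/t.\tag{4}$$

**Lemma 5.2.** For every $\Sigma$ there are a set $S$ of sites, a vector $o'\ge0$ and an integer $s^-$ with $\sum_Qq_Q^--O(\Lambda/t)\le s^-\le\sum_Aq_A^-$ such that:

- $\sum_Ab_A+|S|\le n(V)+s^--s^++O(\Lambda/t)$;
- $o'(V)\le o(V)-s^0-\frac{11}{16}s^-$;
- $(\xi-o')^+$ can be shipped into $(\xi-o')^-$ and $S$ at cost $O(\Lambda)$, where $S$ has unlimited capacity;
- the site cost of $S$ is $O(B+\Lambda+ts)$, where $s=s^++s^0+s^-$.

*Proof.* Cancel waste against outliers within each group. In the compressed graph, $\xi-q$ can then be shipped at cost $2\Lambda$ with $z_1=o(V)-s^0$ outliers. By duality, the least cost of shipping $a$ with $z_1$ outliers is the maximum of $\langle\phi,a\rangle-\pi z_1$ over Lipschitz $\phi$ with values in $[0,\pi]$, $\pi\ge0$.

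*Separating opposite units.* On the ordinary sites, run the Hungarian method until time $t/32$, with the units of $q^-$ as clients and those of $q^+$ as slots. Delete the matched pairs from $q$, obtaining $\hat q$. Its opposite units are at least $t/32$ apart. We claim that $\xi-\hat q$ can be shipped at cost $14\Lambda$ with $z_1$ outliers.

Given $\phi$ and $\pi>0$, put $\tau=\min\{\pi/2,t/32\}$. Let $\Delta=2\chi_\tau-(2\tau/\pi)\phi$ on ordinary sites and $\Delta=0$ on groups. Then $\Delta$ is 3-Lipschitz, $|\Delta|\le t/16$, and $0\le\phi+\Delta\le\pi$. Also $\langle\Delta,-\hat q\rangle\ge0$.

Let the matching at time $\tau$ have cost $c$, and let $j$ further pairs be matched by time $t/32$. Then $\langle\chi_\tau,\hat q-q\rangle=c+\tau j$ and $\langle\phi,\hat q-q\rangle\ge-c-\pi j$. Either $j=0$ or $\tau=\pi/2$, and in both cases $\langle2\phi+\Delta,\hat q-q\rangle\ge0$.

Apply Lemma 3.2 on the ordinary sites twice: to $-q$ with $\omega=\Delta^+/3$, and to $q$ with $\omega=\Delta^-/3$. Call the maximizers $\psi_1$ and $\psi_2$. The function $\phi'=\phi+3\psi_1-3\psi_2$ is 7-Lipschitz with values in $[0,\pi]$, and
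$$\langle\phi',\xi-q\rangle\ge\langle\phi,\xi-q\rangle+\tfrac12\langle\Delta,-q\rangle\ge\langle\phi,\xi-\hat q\rangle .$$
The left side is at most $14\Lambda+\pi z_1$, which proves the claim. Let $\hat o$ be the outliers of this shipment.

*Removing negative units.* We show that $T_{t/32}(\frac34\hat q^--\hat o)\le14\Lambda$. A test function $\phi$ may be lowered to the maximum of $(\phi(A)-D(A,\cdot))^+$ over the sites with $\hat q_A<0$. It then vanishes wherever $\hat q>0$. By Lemma 3.1 on ordinary sites and $\xi\ge-1/4$ on groups, $\langle\phi,\xi\rangle\ge-\frac14\langle\phi,\hat q^-\rangle$. Therefore
$$\langle\phi,\tfrac34\hat q^--\hat o\rangle\le\langle\phi,\xi-\hat q-\hat o\rangle\le14\Lambda .$$

So all but $448\Lambda/t$ of $\frac34\hat q^-$ can be shipped into $\hat o$ at cost $14\Lambda$. Obtain $o'$ by deleting the part of $\hat o$ that receives it. Then $T(\xi-\hat q^+-o')\le28\Lambda$.

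Let $S=\{\hat q>0\}$. Put $s^-=\hat q^-(V)$ if this is at least $16\cdot448\Lambda/t$, and $s^-=0$ otherwise. The first three claims follow.

For the fourth, redirect the crossing flow of a group to its center, and change its count there to the target $m$. Then cancel waste against outliers. This costs $O(\Lambda_Q+t|n(Q)-m|+t\min\{w(Q),o(Q)\})$. Sum over the groups. ∎

Call a solution *closable* if $w(A)\ge\frac7{16}(n(A)-m_A)$ at every site. If its count exceeds $M$, we can *close* a center: choose a site with $n(A)>m_A$, move $7/16$ of waste to its center, and replace a center there by $9/16$ of outliers. This costs at most $18t$. Closings and trades preserve closability. Closings also preserve
$$\Phi=o(V)+\tfrac9{16}\,n(V).$$

**Theorem 5.3.** In polynomial time we can compute a list of closable solutions with the following property, for an absolute constant $C$. For a solution $\Sigma$, put $\mathrm{err}=C(\hat B+\Lambda)/t$. Some member of the list has

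- count at most $n(V)+s^--s^++\mathrm{err}$;
- outliers at most $o(V)-s^0-\frac{11}{16}s^-$, rounded up to a multiple of $1/(16u)$;
- cost at most $t\cdot\mathrm{err}+Cts$.

For a convex combination of two solutions with at most $z$ outliers, some member satisfies the averaged bounds, with 2 added to the count and 1 to the outliers. It has at most $z$ outliers.

*Proof.* Split $\xi^+$ into clients and $\xi^-$ into slots, each of mass $1/(16u)$, and compute the marginal costs $c_v$. Apply Lemma 4.1 with $\omega=\min\{\pi,D(\cdot,S)\}$ and the set $S$ of Lemma 5.2. The resulting $\phi$ vanishes on $S$, so for every $\pi$,
$$\frac1{16u}\sum_v\min\{c_v,D(v,S),\pi\}\le\langle\phi,\xi\rangle\le O(\Lambda)+\pi\,o'(V).$$
Hence, after dropping the most expensive clients of mass $o'(V)$, rounded up, the terms $\min\{c_v,D(v,S)\}$ have weighted sum $O(\Lambda)$.

Guess $|S|$ and the number of dropped clients. Also guess, within a factor of 2, a bound $F=\Theta(\hat B+\Lambda)$ on this sum and a bound $G=\Theta(\hat B+\Lambda+ts)$ on the site cost. Each guess contributes one member to the list.

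Form a capped instance. The clients above are optional, with weight $1/(16uF)$. A group $Q$ has opening cost $g_Q^1/G$, and carries a mandatory client with cap $18t$ and weight $g_Q^0/(18tG)$. Because of the tentacle, this client pays $g_Q^0/G$ exactly when $Q$ is closed.

Lemma 4.2(a) and (1) give a new set $S$ with site cost $O(G)$. They also give outliers $o\le\xi^+$, vanishing on $S$, such that $\xi-o$ is shipped into slots and $S$ at cost $O(F)$. For convex combinations, use Lemma 4.2(b) first.

It remains to restore the capacities. For $A\in S$, let $\kappa_A=1/8$ if $A$ is ordinary and $\kappa_A=\xi_A^+$ if it is a group. Put $\kappa=0$ elsewhere. Let $\phi\ge0$ be Lipschitz and at most $t/4$ on $S$.

The function $\min\{\phi,2D(\cdot,S)\}$ has inner product $O(F)$ with $\xi-o$. The remainder of $\phi$ is 3-Lipschitz and lies below $\max_{A\in S}(\phi(A)-D(A,\cdot))^+$. By Lemma 3.1, its inner product with $\xi$ is at most $\langle\phi,\kappa\rangle$. Duality now gives an overflow $y\ge0$ on $S$ with
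$$T(\xi-o-\kappa-y)+\tfrac t4\,y(V)=O(F).$$

Use the local solutions with count $b_A+1$ on $S$ and $b_A$ elsewhere. Add $E_A=\lfloor16y_A\rfloor$ further centers at each $A\in S$, and carry out this shipment. The tentacles pay for the distances inside groups.

A site of $S$ keeps waste at least $1+E_A-\kappa_A-y_A$. If $E_A\ge1$, this is at least $\frac7{16}(1+E_A)$. If $E_A=0$ and $b_A=m_A$, it is at least $7/16$. In all other cases $n(A)\le m_A$, so the solution is closable. ∎

All these costs are measured in the glued metric. Undoing the gluings adds at most $\hat B$.

## 6 Capacitated $(k,z)$-Median

A solution has *slack* $\beta\ge0$ if it is a $(k-\beta,z)$-solution or a $(k+\beta,z-\beta)$-solution, with $\beta$ an integer. Mirroring exchanges the two kinds, and trades make the second kind feasible. Once $\eta$ is fixed in the two proofs below, $\hat B=O(B)$.

**Lemma 6.1.** Suppose a feasible solution of cost at most $B$ exists, and let $t$ be a scale. For an integer $a=\lfloor O(B/t)\rfloor$, we can find in polynomial time either

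(i) a $(k+3a,z)$-solution of cost $O(B+t)$, or

(ii) a solution with some slack $\beta$ and cost $O(B+t+t\beta)$.

*Proof.* Apply round or cut to the pairs $(x,\nu)$ with $x\ge0$, $\sum x_ed_0(e)\le B$ and $0\le\nu\le\sigma+z$. Run Algorithm 2 on $x$. If an inequality of Lemma 5.1 is violated, return it. Otherwise consider the affine function
$$\Psi(x,\nu)=17C(\hat B+\Lambda(x))-tH(\nu).$$
For small $\eta$, Lemma 5.1 gives $\Psi\le34C\hat B$ at the current point. We show that the procedure below succeeds if the optimum has $\Psi\le48C\hat B$. Its failure therefore yields the cut $\Psi\ge48C\hat B$.

Put $a=\lfloor3C\hat B/t\rfloor$. By (4) and Lemma 5.2, the optimum has $H\le(s-48)^++\mathrm{err}$, for $C$ large enough. Hence
$$\mathrm{err}\le3C\hat B/t+(s-48)^+/16.\tag{5}$$

Let $k'=\max\{k,M\}$, and take the member of the list for the optimum. Close centers until the count is at most $k'$ or $s^-$ closings have been made. We try every member and every number of closings. The result has at most $z$ outliers, count at most $k'+\mathrm{err}$, and
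$$\Phi\le z+\tfrac9{16}(k+\mathrm{err})-s/8+1 .$$
Trade the spare outliers for centers. The count becomes at most $k'+\mathrm{err}-(s/8-2)^+$. By (5), this closable solution has
$$\text{count}\le k'+3C\hat B/t-(s-48)^+/16,\qquad\text{cost}=O\big(B+t+t(k'-\text{count})^+\big).$$
If $M\le k+2a$, this gives (i) or (ii).

If $M>k+2a$, run the same procedure on the mirrored instance, with the same sites. There $k'=-k$. If the resulting count is at most $-k$, we have (ii). Otherwise the cost is $O(B+t)$, and at most $3a$ closings bring the count to $-k-2a$. They add at most $27a/16\le2a$ outliers. The mirror image of this $(-k-2a,\sigma+2a)$-solution is a $(k+2a,z)$-solution. ∎

A solution of type (ii) may have far more slack, and cost, than we need. The next lemma uses only a small fraction of it.

**Lemma 6.2.** Let $\lambda\ge t_0$, and let $a\ge0$ be an integer with $\bar a\ge\max\{a,1\}$. Suppose we are given

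- a $(k+a,z)$-solution $\Sigma_1$ and a $(k-a,z+a)$-solution $\Sigma_1'$, each of cost at most $\lambda\bar a$;
- a solution $\Sigma_2$ with slack $\beta\ge10\bar a$ and cost at most $\lambda\beta$.

Then we can find a feasible solution of cost $O(\lambda\bar a)$ in polynomial time.

*Proof.* Run Algorithm 2 with
$$x=x^{\Sigma_1}+x^{\Sigma_1'}+(10\bar a/\beta)\,x^{\Sigma_2},\qquad B=12\lambda\bar a,$$
at a scale $t=\Theta(\lambda)$ with a large constant factor. The hypotheses are symmetric under mirroring, so assume $k\ge M$. Pad $\Sigma_1$ to count $k+a$.

For $\Sigma_1$, put $s_1=s^++s^0+\sum_Aq_A^-$. Lemma 5.1 and (4) give $\gamma|Y_H|/8\le s_1+\Lambda(x)/t$. Substitute this into the first bound of Lemma 5.1. For any fixed $\zeta>0$, taking $\eta$ small and then $t/\lambda$ large gives
$$(\hat B+\Lambda(x))/t\le\zeta(\bar a+s_1).\tag{6}$$
We take $\zeta=1/(1001C)$, where $C\ge1$.

*Case 1: $s_1\ge1000\bar a$.* We repair $\Sigma_1$ directly. The flow across the boundary of an ordinary site is at most $65\eta<1/16$. Across the boundaries of groups it totals at most $\Lambda(x)/(18t)$.

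Apart from at most $s_1/500$ exceptions of each kind, the following therefore hold, with disjoint amounts within each kind.

- Each unit of $s^+$ has a unit of waste in its site.
- Each unit of $q^-$ has $11/16$ of outliers in its site.
- Each unit of $(n(A)-m_A)^+$ has $7/16$ of waste in its site.

There are at least as many units of the third kind as of the second, because $n(V)\ge M$ and $m_A\ge b_A$. One of the three terms of $s_1$ is at least $s_1/3$.

If it is $s^+$, gather $a$ units of waste and remove $a$ centers. If it is $s^0$, cancel $a$ units of outliers against waste. If it is the third term, do the following $8a$ times: open a center for $11/16$ of outliers, and close one elsewhere. Each such pair saves $1/8$ of outliers. In the last two cases, finish with $a$ trades. Every operation costs $O(t)$.

*Case 2: $s_1<1000\bar a$.* Let $s_2$ be the value of $s$ for $\Sigma_2$. Combine $\Sigma_1$ and $\Sigma_2$ in Theorem 5.3, giving $\Sigma_2$ the weight
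$$\theta=\min\{10\bar a/\beta,\ 40\bar a/s_2\}.$$
By (6), the averaged value of $\mathrm{err}$ is at most $\bar a$. So some member of the list has cost $O(t\bar a)$, count $k+O(\bar a)$, at most $z$ outliers, and
$$\Phi\le z+\tfrac9{16}(k+a+\bar a+2)+1-\theta\big(\tfrac7{16}\beta+\tfrac18s_2\big)\le z+\tfrac9{16}k .$$
The last step holds because the subtracted term is at least $4\bar a$. If the count exceeds $k$, close centers until it equals $k$, which is possible since $k\ge M$. As $\Phi$ is preserved, at most $z$ outliers remain. The closings cost $O(t\bar a)$. ∎

**Theorem 6.3.** Capacitated $(k,z_0)$-median has a deterministic polynomial-time $O(1)$-approximation in every metric space. It opens at most $k$ centers, discards at most $z_0$ points, and assigns at most $u$ points to each center.

*Proof.* Guess a power of two $B$ within a factor of 2 above $\mathrm{OPT}/u$. If $\mathrm{OPT}=0$, a sufficiently small $B$ forces the integral output cost to be zero. Choose $t_0$ with $(\sigma+z+1)t_0\le B$.

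For $t=t_0,t_1,\dots$, apply Lemma 6.1 to both the instance and its mirror image. Stop at the first scale at which either run returns a solution $\Sigma_2$ with slack, say $\beta$. This happens at some $t=O(B)$, because outcome (i) has slack 0 once $a=0$.

If $t=t_0$, then $\beta\le\sigma+z$, and $\Sigma_2$ costs $O(B)$.

Otherwise both runs ended in outcome (i) at the previous scale. They supply the solutions $\Sigma_1$ and $\Sigma_1'$ of Lemma 6.2, with cost $O(B)$ and violation $O(B/t)$. Take $\bar a=\Theta(B/t)$ and $\lambda=\Theta(t)$ with large enough constants. If $\beta<10\bar a$, then $\Sigma_2$ costs $O(B)$. If not, Lemma 6.2 gives a feasible solution of cost $O(B)$.

In every case, Lemma 2.1 turns the result into a clustering of cost $O(\mathrm{OPT})$. ∎
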